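\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

\title{Every central simple algebra over the function field of a surface
over a finite field is split by radicals of the ground field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a field of transcendence degree at most two over $\F_p$ and let
$L$ be a finite extension of $K$. We show that every central simple
$L$-algebra is split by adjoining roots of elements of $K$. Hence the maximal
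radical extension of $K$ has cohomological dimension at most one, as
conjectured by Bogomolov and Positselski. The field of constants may be
finite, so the result applies to $\F_p(x,y)$. To our knowledge, the only
finitely generated fields known to satisfy the conjecture were the finite and
the global fields.
\end{abstract}

\section{Introduction}

Much of what is known about splitting fields of arbitrary central simple
algebras comes from the following theorem \cite{MS}.

\medskip
\noindent{\bf Theorem} (Merkurjev--Suslin). If $L$ contains a primitive
$n$-th root of unity, then every central simple $L$-algebra of exponent
dividing $n$ is Brauer equivalent to a tensor product of symbol algebras
$(f,g)_n$ with $f,g\in L^\times$.
\medskip

As in \cite{AR}, we call an extension of a field $K$ \emph{radical} if it is
generated by elements having a power in $K^\times$. The algebra $(f,g)_n$ is
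split by $L(\sqrt[n]{f})$. Thus, in the presence of roots of unity, every
Brauer class has a radical splitting field.

Without roots of unity much less is known. Aljadeff and del R\'{\i}o
\cite{AR} proved that the classes of projective Schur algebras are exactly
those of the radical abelian algebras, that is, crossed products of an abelian
radical extension with a cocycle whose values are radicals. These need not
exhaust $Br(K)$ \cite{AS}. Two questions remain. Is every Brauer class at
least split by a radical extension? And do any Brauer classes survive over the
fields lying above the maximal radical extension? The Merkurjev--Suslin
theorem answers neither, for a reason pointed out in \cite{AR}: whether an
extension is radical depends on the ground field. Applied to a finite
extension $L$ of $K$, for instance a cyclotomic one, the theorem produces
radicals of $L$, whereas we want radicals of $K$.

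Let $K_{rad}$ be the field obtained by adjoining to $K$ all roots of all its
elements, inside an algebraic closure. The expected answer to both questions
is the following.

\medskip
\noindent{\bf Conjecture} (Bogomolov, Positselski). For every field $K$, the
absolute Galois group of $K_{rad}$ has cohomological dimension at most one.
\medskip

This is Positselski's extension \cite{Po} of Bogomolov's freeness conjecture
\cite{Bo}, which concerns fields containing an algebraically closed field. It
is known for global fields \cite{Po} and for fraction fields of
two-dimensional excellent henselian local domains with algebraically closed
residue field of characteristic zero \cite{COP}. Its pro-$\ell$ form is known
when the maximal pro-$\ell$ Galois group is of elementary type \cite{QW}. Its
bearing on a question of Tits about torsors is explained in \cite{CGR}.

We prove the conjecture for all fields of transcendence degree two over a
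finite field. We do not settle it in higher transcendence degree or in
characteristic zero.

\begin{theorem}\label{Main}
Let $K$ be a field of transcendence degree at most two over $\F_p$. Then
$Br(F)=0$ for every algebraic extension $F$ of $K_{rad}$. Equivalently, the
absolute Galois group of $K_{rad}$ has cohomological dimension at most one.
\end{theorem}

\begin{corollary}\label{Cor}
Let $K$ be as in Theorem~\ref{Main}.
\begin{enumerate}
\item[(a)] Every central simple $K$-algebra of degree prime to $p$ is Brauer
equivalent to a crossed product of a Galois radical extension of $K$.
\item[(b)] Let $\ell\ne p$ be a prime and let $K_\ell$ be obtained by
adjoining all $\ell$-power roots of elements of $K$. Then the maximal
pro-$\ell$ Galois group of $K_\ell$ is free.
\item[(c)] Every torsor under a smooth connected linear algebraic group over
$K$ is split by a finite radical extension of $K$.
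\end{enumerate}
\end{corollary}

These statements follow from a relative form of the Merkurjev--Suslin theorem,
in which one slot of every symbol is taken from the ground field.

\begin{theorem}\label{Symbols}
Let $K$ be as in Theorem~\ref{Main} and let $F$ be an algebraic extension of
$K$ containing $\overline{\F}_p$. Then every class of order prime to $p$ in
$Br(F)$ is a sum of classes of symbol algebras $(f,g)_n$ with $f\in K^\times$
and $g\in F^\times$.
\end{theorem}

Write $\{K^\times,L^\times\}$ for the subgroup of $K_2(L)$ generated by the
symbols $\{f,g\}$ with $f\in K^\times$. It is all of $K_2(L)$ if $[L:K]\le3$,
by Bass--Tate \cite{BT} and Merkurjev \cite{Me}, but not in general
\cite{Be}. The degrees $n$ in Theorem~\ref{Symbols} are unrestricted, so the
following weaker statement is enough.

\begin{theorem}\label{Tame}
Let $L/K$ be a finite Galois extension of finitely generated fields of
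transcendence degree two over $\F_p$, and let $\alpha\in K_2(L)$. After
replacing $L$ by a finite constant field extension, there are a smooth
projective model $X$ of $L$, an integer $N\ge1$ and
$\eta\in\{K^\times,L^\times\}$ such that $N\alpha-\eta$ has trivial tame
symbol along every curve of $X$.
\end{theorem}

In Section 2 we deduce the other results from Theorem~\ref{Tame} and translate
it into a system of linear equations. There is an unknown for each curve with
a marked point, and an equation for each suitable pair of curves. As in index
calculus, we keep only the pairs whose intersection points are all rational
over a given finite field, so that equations far outnumber unknowns. The
system is then solved by averaging, in the spirit of Garland's vanishing
theorem \cite{Ga}.

The main difficulty is that only finitely many curves of a given degree are
defined over the constant field $\F_q$. Taking norms allows one curve of each
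pair to be defined over a large field, but not both. We therefore pair curves
of large degree $n$ over $\F_q$ with curves of bounded degree over $\F_{q^m}$,
where $n\log n\ll m\ll n^2$. The first inequality makes rational intersections
frequent enough. The second provides many curves over $\F_q$ through most
points of degree $m$. These generic points are treated in Section 3, and the
remaining points in Section 4.

\section{Flags}

Throughout, $k=\overline{\F}_p$. We begin by assuming Theorem~\ref{Tame}.

\begin{proof}[Proof of Theorem~\ref{Symbols}]
In transcendence degree at most one, $Br(F)=0$ by Tsen's theorem. Otherwise we
may replace $K$ by a subfield $\F_p(x,y)$. Let $\ell\ne p$. By the
Merkurjev--Suslin theorem, the map
$\{f,g\}\otimes\ell^{-i}\mapsto(f,g)_{\ell^i}$, defined with a compatible
system of roots of unity, sends $K_2(F)\otimes\Q_\ell/\Z_\ell$ onto the
$\ell$-primary part of $Br(F)$. Consider an element $\alpha\otimes z$. Since
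$\Q_\ell/\Z_\ell$ is divisible, we may replace $\alpha$ by any non-zero
multiple. Multiplying by a power of $p$, we may assume that $\alpha$ is a sum
of symbols whose entries lie in a finite Galois extension $L$ of $K$.

Theorem~\ref{Tame} gives $N\alpha=\eta+\gamma$ in $K_2(FL)$, where $\gamma$
comes from $H^0(X_k,\mathcal K_2)$. For a smooth projective variety over an
algebraically closed field, this group is an extension of a finite group by an
$\ell$-divisible group \cite[Theorem 1.8]{CR}. Hence
$\gamma\otimes\Q_\ell/\Z_\ell=0$. Now apply the norm from $FL$ to $F$. It
multiplies $\alpha$ by $[FL:F]$ and, by the projection formula, sends $\eta$
into $\{K^\times,F^\times\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main} and Corollary~\ref{Cor}]
An algebraic extension $F$ of $K_{rad}$ is perfect, so $Br(F)$ has no
$p$-torsion. It contains $k$ and splits all the symbol algebras of
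Theorem~\ref{Symbols}. Thus $Br(F)=0$. For the reformulation see
\cite[II.3.1]{S}.

For (a), Theorem~\ref{Symbols} with $F=Kk$ shows that the algebra is split by
$K(\mu_n,\sqrt[n]{f_1},\dots,\sqrt[n]{f_i})$ for some $n$ prime to $p$ and
$f_1,\dots,f_i\in K^\times$. For (b), let $F$ be algebraic over $K_\ell$. It
contains $\mu_{\ell^\infty}$, so $Fk/F$ has degree prime to $\ell$. By
Theorem~\ref{Symbols}, $Br(Fk)$ has no $\ell$-torsion, and hence neither has
$Br(F)$. So $cd_\ell(K_\ell)\le1$, which gives (b). Part (c) follows from
Steinberg's theorem \cite[III.2.3]{S} that such torsors are trivial over a
perfect field of cohomological dimension at most one.
\end{proof}

The rest of the paper proves Theorem~\ref{Tame}. Put $G=\Gal(L/K)$ and
$r=|G|$, and let $\F_q$ be the constant field of $L$. We fix the following
data.

\begin{enumerate}
\item A smooth projective model $X$ of $L$ on which $G$ acts, and a $G$-stable
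divisor $Z$ with strict normal crossings outside which the tame symbols of
$\alpha$ are trivial. To obtain them, normalize a projective model of $K$ in
$L$, apply Lipman's canonical resolution \cite{Li}, and blow up $G$-orbits of
points. The action need not be $\F_q$-linear. We may assume $Z\neq\emptyset$.

\item A finite $G$-stable set $\Sigma$ of closed points of $Z$ which contains
the zeros and poles of the tame symbols of $\alpha$, and which meets each
component of $Z$ in points of at least two $G$-orbits.

\item A function $f\in K^\times$ whose divisor is $rZ$ near $\Sigma$. One
takes the norm of an equation of $Z$ in the semilocal ring of $\Sigma$. Let
$B\supseteq Z$ be the support of $\Div f$, a reduced $G$-stable curve.

\item A very ample line bundle $A$ with $h^*A\cong A$ for all $h\in G$, such
that every subscheme of $X_k$ of length at most $7$ imposes independent
conditions on its sections. One takes $(\bigotimes_h h^*A_0)^{\otimes 8}$ with
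$A_0$ very ample.

\item A smooth curve $H\in|A|$ which misses $\Sigma$ and is not contained in
$B$, and a point $R\in H(\F_q)$ outside $B$. We also require $q>r$. All this
holds after a constant field extension, since one of degree $i$ replaces
$(q,r)$ by $(q^i,ri)$ and preserves 1--4.

\item A closed point $R'$ with trivial stabilizer in $G$ whose orbit misses
$B\cup H$. It exists by Chebotarev's theorem. Let $T$ be the union of $H$, the
first infinitesimal neighbourhood of $R$, and the orbit $GR'$. Let $t$ be a
non-zero section of some $A^{n_1}$ which vanishes on $B\cup T$.
\end{enumerate}

For each $h\in G$ choose a lift $\tilde h\in\Gal(Lk/K)$. It acts on the scheme
$X_k$, and so on its points and curves.

Let $n$ be a large multiple of the class number of $H$. Put $e=n(A\cdot A)$
and $s=re$. There is a section $d_0$ of $A^n$ over $T$ which vanishes on $H$
only at $R$, has non-zero differential at $R$, and vanishes on $GR'$ only at
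$R'$. Let $\D$ be the set of all $d\in H^0(X,A^n)$ which restrict to $d_0$. It
is non-empty by Serre vanishing. We identify $d$ with its divisor $D$, and we
put $D^*=\bigcup_h hD$.

Every component of $D_k$ meets $H$, so it passes through $R$, where $D$ is
smooth. Hence $D$ is geometrically integral. The condition on $GR'$ gives
$hD\ne D$ for $h\ne1$. Thus $D^*$ has $r$ geometrically integral components,
each of degree $e$.

A \emph{flag} is a pair $(E,x)$, where $E$ is an integral curve on $X_k$ and
$x$ is a closed point of its normalization. For a real function $\phi$ on the
set of flags and $\gamma\in K_2(L)$, put
$$\langle\phi,\gamma\rangle=\sum_{(E,x)}\ord_x(\partial_E\gamma)\,\phi(E,x),$$
where $\partial_E$ is the tame symbol. This number does not change if a
constant is added to $\phi$ along a curve. If a divisor $C$ is smooth at $P$,
we write $\phi(C,P)$ for the value at the corresponding flag.

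\begin{lemma}\label{Dual}
To prove Theorem~\ref{Tame}, it suffices to show that
$\langle\phi,\alpha\rangle=0$ for every $\Gal(k/\F_q)$-invariant function
$\phi$ which annihilates $\{K^\times,L^\times\}$.
\end{lemma}

\begin{proof}
Averaging $\phi$ over each of the finite Galois orbits does not change
$\langle\phi,\gamma\rangle$, so invariance is no restriction. By linear
duality there are $N\ge1$ and $\eta\in\{K^\times,L^\times\}$ such that the
tame symbols of $N\alpha-\eta$ have neither zeros nor poles. They are then
roots of unity, all but finitely many equal to $1$. A further multiple makes
them trivial.
\end{proof}

From now on $\phi$ is a function as in Lemma~\ref{Dual}.

\begin{lemma}\label{Equation}
After adding a constant to $\phi$ along each $D\in\D$, there are numbers
$a(C)$, for $C\in|A|(k)$, such that
\begin{equation}\label{E}
\sum_{h\in G}\ \sum_{P\in C\cap h^{-1}D}
\bigl(\phi(D,\tilde hP)-\phi(\tilde hC,\tilde hP)-a(C)\bigr)=0
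\end{equation}
whenever $D\in\D$ and $C$ meets each $h^{-1}D$ transversally.
\end{lemma}

\begin{proof}
For distinct integral curves $E,E'$ put
$$\Phi(E,E')=\sum_x i_x(E')\phi(E,x)-\sum_{x'}i_{x'}(E)\phi(E',x'),$$
where $i_x(E')$ is the order at $x$ of a local equation of $E'$. Extend $\Phi$
bilinearly to divisors without common components. For such divisors,
$\langle\phi,\{g,g'\}\rangle=\pm\Phi(\Div g,\Div g')$.

Put $\Psi(C,D)=\sum_h\Phi(D,\tilde hC)$ and fix $C_0\in|A|(k)$. Given $C$,
write $C-C_0=\Div c$ with $c\in L\F_{q^m}$. The norm of $c$ to $K$ has divisor
$\sum_{\sigma,h}\sigma\tilde h(C-C_0)$, where $\sigma$ runs over
$\Gal(\F_{q^m}/\F_q)$. For $D,D'\in\D$, the divisor $D-D'$ comes from
$L^\times$. Since $\phi$, $D$ and $D'$ are Galois invariant, we get
$$m\sum_h\Phi\bigl(D-D',\tilde h(C-C_0)\bigr)=0.$$
So $\Psi(C,D)-\Psi(C_0,D)$ is independent of $D$. Call it $s\,a(C)$.
Subtracting $\Psi(C_0,D)/s$ from $\phi$ along $D$ gives $\Psi(C,D)=s\,a(C)$,
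which is (\ref{E}).
\end{proof}

\section{Generic points}

Let $m$ be any integer with $n^{6/5}\le m\le2n^{6/5}$. Put $Q=q^m$ and
$j=\lfloor m^{1/3}\rfloor$. In this section ``rational'' means
$\F_Q$-rational. A closed point of $X$, or a rational point above it, is
\emph{generic} if
\begin{itemize}
\item the closed point has degree $m$;
\item it is not a zero of any non-zero element of $H^0(X,A^j)$;
\item its stabilizer in $G$ is trivial.
\end{itemize}
This notion is $G$-invariant. For $n$ large, $t$ does not vanish at a generic
point.

\begin{proposition}\label{Generic}
Let $n$ be large and let $P$ be a generic point. Then $\phi(D,P)$ is the same
for all $D\in\D$ such that $P\in D$ and $D^*$ is smooth at $P$.
\end{proposition}

The proof needs three lemmas and some conventions. The letter $\eps$ denotes
any quantity of absolute value at most $Q^{-c}$ for $n$ large. The constant
$c>0$ may change from one occurrence to the next. Both $c$ and the meaning of
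``large'' depend only on the data 1--6. ``Almost all'' means all but a
proportion $\eps$. The numbers $m$, $s$, $(e!)^r$ and $\#H^0(X,A^j)$ are all
$Q^{o(1)}$, so multiplying $\eps$ by any of them gives $\eps$ again. By
Markov's inequality, a non-negative function with mean $\eps$ is $\eps$ almost
everywhere.

\begin{lemma}\label{Interpolation}
\begin{enumerate}
\item[(a)] Let $\E\subseteq\D$ be a non-empty union of cosets of
$tH^0(X,A^{n-n_1})$. For any three distinct generic closed points, the
$1$-jets at these points of a random element of $\E$ are independent and
uniformly distributed.
\item[(b)] The surface $X$ has $(1+\eps)Q^2$ rational points, almost all of
them generic. Every $D\in\D$ has $(1+\eps)Q$ rational points, almost all of
them generic and smooth on $D^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We do not use the condition on stabilizers. Embed $X$ by $A$. Recall that
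a reduced curve of degree $d$ is cut out as a set by forms of degree $d$, and
that its Hilbert function at $w$ is at least $\sum_{i\le w}\min(i+1,d)$.

Let $P$ be one of the points. Vanishing at $P$ imposes $m$ linear conditions,
so $P$ lies on an integral curve $E$ over $\F_q$ of degree $d=O(\sqrt m)$. As
$P$ is generic, $d>j$. Put $w=\lceil4m/j\rceil$. Then $w\ge d$, and the
Hilbert function of $E$ at $w$ is at least $j(w-j)>m$. So some form of degree
$w$ vanishes at $P$ but not on $E$. It follows that the sections of $A^w$
vanishing at $P$ have finitely many common zeros.

Let $I$ be the product of the squares of the ideals of the three points. By
what we have shown, over $k$ there are sections $F_1,F_2$ of $I\otimes A^{6w}$
with finite common zero scheme $W$. Since $w=O(n^{4/5})$, the Koszul complex
of $F_1,F_2$ and Serre vanishing show that $H^0(X_k,A^{n-n_1})$ maps onto the
sections over $W$. It therefore maps onto the sections over the subscheme
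defined by $I$. This surjectivity descends to $\F_q$, and $t$ is invertible at
the three points.

(b) The total counts are the Weil estimates. The curve $D$ has arithmetic
genus $O(n^2)$, and $D^*$ has $O(n^2)$ singular points. The first condition of
genericity excludes at most $Q^{1+o(1)}$ points of $X$ and $Q^{1/2+o(1)}$
points of $D$. The second excludes at most $Q^{1+o(1)}$ points of $X$ and,
since $D$ is integral and $j<n$, at most $Q^{o(1)}$ points of $D$. A closed
point of $D$ fixed by $h\ne1$ lies on $hD$, so the third excludes $O(n^2)$
points of $D$. By (a), a point satisfying the first two conditions lies on a
proportion $1/Q$ of the curves of $\D$. By double counting, the third
condition excludes $O(n^2Q)$ further points of $X$.
\end{proof}

Let $S$ be a set of at most three rational points, and let $\Lambda$ be the
space of sections of $A$ over $\F_Q$ which vanish on $S$. A \emph{random curve
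$C$ through $S$} is the zero scheme of a random element of $\Lambda$. The zero
section occurs with probability $\eps$ and is ignored. Any geometric point
outside $S$ lies on $C$ with probability at most $1/Q$. For rational points
outside $S$, these events have probability exactly $1/Q$ and are pairwise
independent. So if $F$ is a function on $X(\F_Q)$ with $|F|\le1$, Chebyshev's
inequality gives, for almost all $C$ through $S$,
\begin{equation}\label{Sample}
\sum_{P\in C(\F_Q)}F(P)=\frac1Q\sum_{P\in X(\F_Q)}F(P)+\eps Q .
\end{equation}

The next lemma is a Chebotarev estimate for hyperplane sections of a familiar
kind (see \cite{En}). We need it with an error term which remains useful as
the degree grows.

\begin{lemma}\label{Split}
Let $Z_1,\dots,Z_l$, with $l\le2r$, be distinct geometrically integral curves
in $|A^n|$. Assume that $Z_i$ contains $t_i$ points of $S$ and is smooth at
them. The probability that a random curve through $S$ meets every $Z_i$ in $e$
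distinct rational points is
$$(1+\eps)\prod_i\frac1{(e-t_i)!}.$$
The same holds if we also require that it pass through no point outside $S$
common to two of the $Z_i$.
\end{lemma}

\begin{proof}
The last requirement concerns $O(n^2)$ points, so it fails with probability
$\eps$. For the same reason we may work in an affine chart over $\F_Q$ which
contains $S$ and meets every $Z_i$. Let $V^\circ$ be the variety of tuples
$(c,(x_{i\lambda}))$, where $0\ne c\in\Lambda$ and
$x_{i1},\dots,x_{i,e-t_i}$ are distinct zeros of $c$ on $Z_i\setminus S$ in
the chart. It is a covering, with group $\prod_i\mathfrak S_{e-t_i}$, of an
open subset of $\Lambda$. This subset is non-empty. Indeed, tangency to $Z_i$
at a given smooth point outside $S$ imposes two conditions. Tangency at a
point of $S$, or passage through a given point outside $S$, imposes one.

We claim that the geometric monodromy group is the whole product. The triples
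$(c,x,y)$, where $x\neq y$ are smooth points of $Z_i\setminus S$ and zeros of
$c$, form a vector bundle over an irreducible surface. So the group is doubly
transitive on the $i$-th set of zeros. Now fix a smooth point $x\notin S$ of
$Z_i$ lying on no other $Z_{i'}$. The same count of conditions gives a section
$c$ with a double zero on $Z_i$ at $x$ and only simple zeros elsewhere on
these curves. Over the strict henselization of $\Lambda$ at $c$, the simple
zeros give sections, while $x$ gives a local scheme of degree two. This scheme
is irreducible, because the incidence variety is a vector bundle over $Z_i$
near $x$ and hence smooth. So the group contains a transposition of the $i$-th
set which fixes the other sets pointwise. Its conjugates generate the $i$-th
factor, and the claim follows.

Thus the closure $V$ of $V^\circ$ in affine space is geometrically
irreducible, of dimension $v=\dim\Lambda$. By B\'ezout's inequality its degree
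satisfies $\delta\le(2e)^{le}=Q^{o(1)}$. By \cite[Theorem 7.1]{CM}, for such a
variety and $Q>2(v+1)\delta^2$,
$$|\#V(\F_Q)-Q^v|\le(\delta-1)(\delta-2)Q^{v-1/2}+5\delta^{13/3}Q^{v-1}.$$
The complement of $V^\circ$ lies in $O(e^2)$ proper linear sections of $V$,
each with at most $\delta Q^{v-1}$ rational points. Hence
$\#V^\circ(\F_Q)=(1+\eps)Q^v$. Each section to be counted has
$\prod_i(e-t_i)!$ rational preimages, and the other sections have none.
\end{proof}

We now put (\ref{E}) in a form suited to averaging. Call a generic point $P$
of $D$ \emph{ordinary} if $D^*$ is smooth at $P$. Let $b(P)$ be the mean of
$\phi(D,P)$ over the curves $D\in\D$ on which $P$ is ordinary. Put
$\theta(D,P)=\phi(D,P)-b(P)$ for these pairs, and $\theta(D,P)=0$ for all
other pairs. Proposition~\ref{Generic} says that
$$M=\max|\theta|$$
is zero. Let $\bar\theta(D)$ be the mean of $\theta(D,P)$ over the ordinary
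points of $D$. Let $\beta(P)$ be the mean of $\bar\theta(D)$ over all $D\in\D$
through $P$. The sum of all values of $\theta$ is zero. So by
Lemma~\ref{Interpolation}, the mean of $\bar\theta$ over $\D$ and the mean of
$\beta$ over the generic points are both $\eps M$.

A \emph{site} is a pair $\omega=(h,P)$, where $h\in G$ is its \emph{label} and
$P$ is a generic rational point. It lies on $C$ if $P\in C$, and on $D\in\D$
if $\tilde hP\in D$. Put
$$\theta(D,\omega)=\theta(D,\tilde hP),\qquad
\beta(\omega)=\beta(\tilde hP),$$
$$\psi(C,\omega)=\phi(\tilde hC,\tilde hP)+a(C)-b(\tilde hP),$$
with $\psi(C,\omega)=0$ if $C$ is singular at $P$. We say that $C$
\emph{splits} $D$ if it meets $D^*$ in $s$ distinct rational points. If these
points are also generic, then $C$ and $D$ have exactly $e$ common sites of
each label, and (\ref{E}) becomes
\begin{equation}\label{E2}
\sum_{\omega\in C\cap D}\theta(D,\omega)=\sum_{\omega\in C\cap D}\psi(C,\omega).
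\end{equation}
For two sites $\omega,\omega'$, put $e'=e-1$ if their labels agree and $e'=e$
otherwise. For fixed $\omega$, the sum of $e'$ over the labels of $\omega'$ is
$s-1$.

The next lemma solves (\ref{E2}) for $\psi$. Case (II) is used only in
Section 4.

\begin{lemma}\label{Solve}
Let $P_0$ be a rational point. Assume that either \textup{(I)} $P_0$ is
generic, or \textup{(II)} $P_0\in B$ and $M=0$. One can attach to each curve
$C$ through $P_0$ numbers $c_h$, $h\in G$, with sum zero, so that the
following holds for every $D_0\in\D$ and almost all $C$ through $P_0$. Each
rational point $P$ of $C\cap D_0^*$, except $P_0$ in case \textup{(II)}, is
generic, and each site $\omega=(h,P)$ over it satisfies
$$\psi(C,\omega)=c_h+(s-1)\beta(\omega)+\eps M .$$
\end{lemma}

\begin{proof}
In case (I) put $\E=\D$. In case (II) put $\E=\{D\in\D:P_0\notin D^*\}$. This
is a union of cosets of $tH^0(X,A^{n-n_1})$, since $t$ vanishes on $B$. It is
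non-empty, for the following reason. A closed point of $B\cap T$ lies on no
$D\in\D$. Any other closed point of $B$ lies on a proportion at most $1/q$ of
them, since the ideal of $T$ twisted by $A^n$ is globally generated. Finally,
$q>r$. So Lemma~\ref{Interpolation}(a) applies in both cases, and in
particular $|\E|\ge Q^3$.

Call two rational points \emph{related} if their closed points lie in the same
$G$-orbit. Each point is related to at most $rm$ points. Put
$$\rho=e/(e!)^r,\qquad \nu=\rho\,|\E|/Q^2.$$
For a function $F$ on $\E$, let $N_C(\omega;F)$ be the sum of $F(D)$ over the
curves $D\in\E$ which contain $\omega$ and are split by $C$. Define
$N_C(\omega,\omega';F)$ in the same way with two sites.

\medskip
\emph{Step 1: these sums are close to their expected values.}
Let $\omega=(h,P)$, with $P$ equal or unrelated to $P_0$. Let
$\omega'=(h',P')$, with $P'$ unrelated to $P$ and $P_0$. Take
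$S=\{P_0,P,P'\}$. By Lemma~\ref{Interpolation}(a), exactly $|\E|/Q^2$ curves
of $\E$ contain both sites. For almost all of them, $D^*$ is smooth at $P$ and
$P'$ and contains no other point of $S$. By Lemma~\ref{Split}, a random $C$
through $S$ splits such a $D$ with probability $(1+\eps)e'\rho$. It splits two
of them, in different $G$-orbits, with probability $(1+\eps)(e'\rho)^2$. So
almost all pairs of these events have covariance $\eps$.

Let $|F|\le1$, and let $F_{\omega\omega'}$ be the mean of $F$ over the curves
of $\E$ containing both sites. Expanding the square and applying
Cauchy--Schwarz, we find that the mean of
\begin{equation}\label{Conc}
\bigl|N_C(\omega,\omega';F)-e'\nu F_{\omega\omega'}\bigr|
\end{equation}
over the curves $C$ through $S$ is $\eps\nu$. In the same way, with
$S=\{P_0,P\}$ and the analogous notation, the mean of
$|N_C(\omega;F)-\nu QF_\omega|$ is $\eps\nu Q$.

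\medskip
\emph{Step 2: good sites.}
Let $\omega$ be as in Step 1. We claim that almost all $C$ through $P_0$ and
$P$ satisfy
\begin{align}
&N_C(\omega;1)=(1+\eps)\nu Q,\qquad
N_C(\omega;\theta(\cdot,\omega))=\eps M\nu Q,\label{G1}\\
&\sum_{\omega'}\bigl|N_C(\omega,\omega';1)-e'\nu\bigr|=\eps\nu Q,\label{G2}\\
&\sum_{\omega'}N_C(\omega,\omega';\theta(\cdot,\omega'))
=\bigl((s-1)\beta(\omega)+\eps M\bigr)\nu Q,\label{G3}
\end{align}
where $\omega'$ runs over the sites of $C$ whose point is unrelated to $P$ and
$P_0$. The statements involving $\theta$ are trivial in case (II).

Formula (\ref{G1}) follows from Step 1, since $\theta(\cdot,\omega)$ has mean
zero. Formula (\ref{G2}) follows by summing (\ref{Conc}), since each of the
$O(Q^2)$ sites lies on $C$ with probability $1/Q$. For (\ref{G3}), let
$\tau(\omega')$ be the mean of $\theta(D,\omega')$ over the curves $D$
containing $\omega$ and $\omega'$. By (\ref{Conc}) and then (\ref{Sample}),
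the left side equals $\nu Q^{-1}\sum e'\tau(\omega')$ up to $\eps M\nu Q$,
where $\omega'$ is no longer required to lie on $C$. For each label,
interchanging the sums over $D$ and $\omega'$ gives
$\sum\tau(\omega')=(\beta(\omega)+\eps M)Q^2$, by Lemma~\ref{Interpolation}.
This proves the claim.

Fix the exponents in (\ref{G1})--(\ref{G3}). Call a site $\omega$ of $C$
\emph{good} if it is as in Step 1 and these estimates hold. The expected
number of sites of $C$ which are not good is $\eps Q$. Together with
(\ref{Sample}), this shows that almost all $C$ through $P_0$ have two
properties: there are $(1+\eps)Q$ good sites of each label, and the mean of
$\beta$ over the good sites is $\eps M$.

The curve $D_0^*$ has $O(Q)$ rational points, and only $\eps Q$ of them are
non-generic or related to $P_0$. Each point other than $P_0$ lies on $C$ with
probability $1/Q$. So for almost all $C$, the points $P$ in the statement of
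the lemma are generic and all sites over them are good.

\medskip
\emph{Step 3: the values of $\psi$ at good sites.}
Fix $C$ with the two properties above. For the other curves put $c_h=0$.
Subtract from $\psi(C,\cdot)$ constants $c_h$, depending on the label and with
sum zero, so that its mean over the good sites of each label becomes the same
number $\bar\psi$. This does not affect (\ref{E2}). Let $M'$ be the maximum of
$|\psi|$ over the good sites after this subtraction.

Let $\omega$ be good. For each $D$ counted by $N_C(\omega;1)$, the curve $C$
meets $D^*$ in $s-1$ further points. By (\ref{G1}), this makes
$(s-1+\eps)\nu Q$ incidences in all. By (\ref{G2}), the good sites $\omega'$
occurring there already account for $(s-1+\eps)\nu Q$ of them. So, after
discarding $\eps\nu Q$ curves $D$, all further intersections are at such
sites. Add the equations (\ref{E2}) of the remaining curves and divide by
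$\nu Q$. By (\ref{G1})--(\ref{G3}),
$$(s-1)\beta(\omega)+\eps M=\psi(C,\omega)+(s-1)\bar\psi+\eps M'.$$
Averaging over the good sites gives $\bar\psi=\eps(M+M')$. Therefore
$$\psi(C,\omega)=(s-1)\beta(\omega)+\eps(M+M').$$
Since $|\beta|\le M$, this forces $M'\le2sM$, and the error is $\eps M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Generic}]
Suppose that $M\ne0$, and scale $\phi$ so that $M=1$. Let $P$ be an ordinary
point of $D\in\D$, and let $\omega=(h,P_0)$ be a site with $\tilde hP_0=P$.
Choose $C$ at random among the curves through $P_0$ which split $D$. By
Lemma~\ref{Split} these form a proportion $Q^{-o(1)}$ of all curves through
$P_0$. So almost all of them satisfy the conclusion of Lemma~\ref{Solve}(I)
for $D_0=D$. By Lemma~\ref{Split} again, any other site $\omega'$
corresponding to an ordinary point of $D$ lies on $C$ with probability
$(1+\eps)e'/Q$.

Substitute the values of $\psi$ into (\ref{E2}), where the $c_h$ cancel, and
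average over $C$. Writing $\bar\beta(D)$ for the mean of $\beta$ over the
ordinary points of $D$, we get
\begin{equation}\label{Key}
\theta(D,P)+(s-1)\bar\theta(D)=(s-1)\beta(P)+(s-1)^2\bar\beta(D)+\eps .
\end{equation}
Averaging over $P$ gives
\begin{equation}\label{Key2}
\bar\theta(D)=(s-1)\bar\beta(D)+\eps .
\end{equation}

Let $\mu$ be the mean of $\bar\theta$ over $\D$, so that $\mu=\eps$, and let
$\|\bar\theta\|^2$ be its mean square. As $P$ runs over the generic closed
points, the functions $D\mapsto1_{P\in D}-1/Q$ are orthogonal by
Lemma~\ref{Interpolation}(a). They have mean square at most $1/Q$, and their
inner products with $\bar\theta$ are $(\beta(P)-\mu)/Q$. By Bessel's
inequality, summing now over the generic rational points,
\begin{equation}\label{Bessel}
\sum_P(\beta(P)-\mu)^2\le mQ\,\|\bar\theta\|^2 .
\end{equation}
Also, by Cauchy--Schwarz,
\begin{equation}\label{CS}
(\bar\beta(D)-\mu)^2\le\frac2Q\sum_{P\in D}(\beta(P)-\mu)^2 .
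\end{equation}

We use these two inequalities twice. Since $\|\bar\theta\|\le1$, the right
side of (\ref{CS}) has mean at most $2m/Q$ over $\D$. Hence
$\|\bar\theta\|=\eps$ by (\ref{Key2}). With this improved bound,
(\ref{Bessel}) shows that the right side of (\ref{CS}) is $\eps$ for
\emph{every} $D$. So $\bar\beta(D)=\eps$ and $\bar\theta(D)=\eps$ for every
$D$, and consequently $\beta(P)=\eps$ for every $P$. Now (\ref{Key}) gives
$M=\eps$, a contradiction for $n$ large.
\end{proof}

\section{The general case}

The points at which $\alpha$ is supported lie on $B$ and are never generic. We
reach them through curves whose other intersection points are generic. Since
$\phi$ is Galois invariant, we may write $\phi(D,x)$ for a smooth closed point
$x$ of a curve $D$ over $\F_q$.

\begin{proposition}\label{Special}
Let $n$ be large, let $x$ be a closed point of $B$, and let $D_1,D_2\in\D$.
Assume that $D_1$ and $D_2$ contain the same subset $O$ of the orbit $Gx$ and
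are smooth along $O$. Then
$$\sum_{y\in O}\phi(D_1,y)=\sum_{y\in O}\phi(D_2,y).$$
\end{proposition}

\begin{proof}
We may assume that $O\ne\emptyset$. Then $\deg x\le n(A\cdot B)$, so we can
choose $m$ in Section 3 to be a multiple of $\deg x$. Let $P_0\in B(\F_Q)$ lie
above $x$. By Proposition~\ref{Generic} we have $M=0$.

Apply Lemma~\ref{Split} to $S=\{P_0\}$ and the components of
$D_1^*\cup D_2^*$. A proportion $Q^{-o(1)}$ of the curves $C$ through $P_0$
meet each component in $e$ distinct rational points, none of which, apart from
$P_0$, lies on two components. So one such $C$ also satisfies the conclusion
of Lemma~\ref{Solve}(II) for both $D_1$ and $D_2$.

Let $G_0=\{h\in G:hx\in O\}$. In equation (\ref{E}) for $C$ and $D_i$, a term
with $P\ne P_0$ equals $\theta(D_i,\omega)-\psi(C,\omega)=-c_h$, where
$\omega=(h,P)$. Therefore
$$\sum_{h\in G_0}\phi(D_i,hx)=
\sum_{h\in G_0}\bigl(\phi(\tilde hC,\tilde hP_0)+a(C)-c_h\bigr).$$
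The right side does not depend on $i$. The left side is
$\sum_{y\in O}\phi(D_i,y)$ times the order of the stabilizer of $x$.
\end{proof}

One more lemma provides the curves to which Proposition~\ref{Special} will be
applied.

\begin{lemma}\label{Curves}
Let $E$ be a component of $Z$, and let $x,x'\in\Sigma\cap E$ lie in different
$G$-orbits. There is $N\ge1$ such that, for $n$ large, some $D_1,D_2\in\D$
have the following properties.
\begin{enumerate}
\item[(a)] They meet $B$ in the same set, which meets $\Sigma$ exactly in
$\{x,x'\}$.
\item[(b)] They are smooth at $x$ and $x'$. Elsewhere they meet $B$
transversally at smooth points of $B$.
\item[(c)] The divisor $D_1-D_2$ cuts out $(N/\deg x)\,x-(N/\deg x')\,x'$ on
$E$, and zero on every other component of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class number of $E$ is finite. So for some $N$ the divisor in (c) is the
divisor of a function $u$ on $E$. Extend $u$ by $1$ to the other components of
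$B$. The residue fields are finite, so after replacing $u$ by a power we may
assume that it is a regular unit on $B\setminus\{x,x'\}$ and equals $1$ on the
scheme $B\cap T$.

We use Poonen's Bertini theorem with Taylor conditions
\cite[Theorem 1.2]{Pn}. It implies that if $W\subset B$ is a finite subscheme
with $B\setminus W$ smooth, then for $n$ large every section of $A^n$ over $W$
extends to a section over $B$ with only simple zeros outside $W$. This gives
$w_2\in H^0(B,A^n)$ such that:
\begin{itemize}
\item $w_2=d_0$ on $B\cap T$;
\item $w_2$ has a zero of order $1+N/\deg x'$ at $x'$ along $E$, and a simple
zero along every other branch of $B$ at $x$ and at $x'$;
\item $w_2$ does not vanish at the other points of $\Sigma$ or at the other
singular points of $B$, and its remaining zeros are simple.
\end{itemize}
At $x$ and $x'$ the curve $B$ is smooth or has an ordinary node, and
$w_1=uw_2$ vanishes there along each branch. So $w_1$ is also a regular
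section over $B$, and it equals $d_0$ on $B\cap T$.

Each $w_i$ glues with $d_0$ to a section over $B\cup T$. By Serre vanishing,
this extends to an element $D_i$ of $\D$. If $x$ or $x'$ is a node of $B$,
then $D_i$ is smooth there, because $w_i$ has a simple zero along one branch.
If it is a smooth point of $B$, we make $D_i$ smooth there by adding a section
which vanishes on $B\cup T$ and has suitable $1$-jets at $x$ and $x'$. Such a
section exists by Serre vanishing again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tame}]
Fix $n$ so large that Proposition~\ref{Special} holds, and that
Lemma~\ref{Curves} holds for the finitely many triples $(E,x,x')$. For
$x\in\Sigma$ put $\lambda(x)=\phi(D,x)$, where $D\in\D$ is any curve which is
smooth at $x$ and meets $Gx$ exactly in $x$. Such curves exist by
Lemma~\ref{Curves}, and $\lambda(x)$ is well defined by
Proposition~\ref{Special}.

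Take $E,x,x',D_1,D_2$ as in Lemma~\ref{Curves}. Since $f\in K^\times$ and
$D_1-D_2$ is the divisor of an element of $L^\times$, we have
$$\Phi(\Div f,D_1-D_2)=0,$$
with $\Phi$ as in the proof of Lemma~\ref{Equation}. We compute the left side
point by point.

A closed point $y\ne x,x'$ of $B\cap D_1$ contributes
$\phi(D_2,y)-\phi(D_1,y)$, multiplied by $\deg y$ and by the multiplicity of
$\Div f$ at $y$. These two factors are constant on $G$-orbits. So the
contributions cancel orbit by orbit, by Proposition~\ref{Special}. By
Lemma~\ref{Curves}(c), the point $x$ contributes
$rN(\phi(E,x)-\lambda(x))$, and $x'$ contributes
$-rN(\phi(E,x')-\lambda(x'))$. Hence
$$\phi(E,x)-\lambda(x)=\phi(E,x')-\lambda(x').$$
Two points of $\Sigma\cap E$ in the same orbit can be compared through a point
in another orbit. So there is a constant $\kappa(E)$ with
$\phi(E,x)=\kappa(E)+\lambda(x)$ for all $x\in\Sigma\cap E$. It follows that
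$$\langle\phi,\alpha\rangle=
\sum_E\kappa(E)\deg\Div(\partial_E\alpha)
+\sum_{x\in\Sigma}\lambda(x)\deg x\sum_{E\ni x}\ord_x(\partial_E\alpha).$$
The first sum vanishes because principal divisors have degree zero. The second
vanishes because the tame symbol followed by the divisor map is zero. Thus
$\langle\phi,\alpha\rangle=0$, and Lemma~\ref{Dual} completes the proof.
\end{proof}

\end{document}
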